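# Sharp distortion bounds and hull numbers for torus knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $p\ge2$, the Gromov distortion of the torus knot $T_{p,q}$ has order exactly $q/\log q$. In particular the distortion of $T_{2,q}$ tends to infinity, as Pardon predicted. We also prove Izmestiev's conjecture that the torus link $T_{p,q}$ has hull number $p$ for large $q$, with a threshold of the optimal order $p^2$. Both results come from one topological theorem: a heavily twisted torus link has a loop following its braid axis that avoids any given small 2-complex.

## 1. Introduction

How much of the complexity of a torus knot must be visible in every embedding? We study two measures of this. Throughout, $2\le p\le q$.

### Distortion

The distortion of a rectifiable simple closed curve $K\subset\mathbb R^3$ is
$$\delta(K)=\sup_{x\ne y\in K}\frac{d_K(x,y)}{|x-y|},$$
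where $d_K$ is arclength distance. The distortion of a knot type is the infimum over its rectifiable representatives.

Gromov [G] asked whether distortion is bounded on all knots, and in particular on torus knots. Pardon [P] showed that it is not, by proving
$$\delta(T_{p,q})\ge p/160 .$$
This bound does not depend on $q$. Pardon wrote that "surely" $\delta(T_{2,q})\to\infty$, but that "a significant new idea" seemed to be needed.

The arguments of Pardon and of Gromov–Guth [GG] estimate conformal length, which is bounded on the knots $T_{2,q}$ (see [S]). The lower bound of Blair–Campisi–Taylor–Tomova [BCTT] is at most a constant times the bridge number, here $p$. Vasudevan [V] has recently developed an approach for fibered knots through their monodromy. Denne–Sullivan [DS] proved $\delta\ge5\pi/3$ for all nontrivial tame knots, and I know of no earlier lower bound for $\delta(T_{2,q})$ that grows with $q$. In the other direction, Studer [S] proved $\delta(T_{2,q})=O(q/\log q)$.

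**Theorem A.** *There is an absolute constant $c>0$ such that every torus knot with $2\le p<q$ satisfies*
$$\delta(T_{p,q})\ \ge\ c\,\frac{q/p}{\log(2q/p)} .$$
*For each $p$ there is a constant $C_p$ with $\delta(T_{p,q})\le C_p\,q/\log q$. Thus $\delta(T_{p,q})\asymp q/\log q$ for every fixed $p\geq 2$.*

We do not claim that the dependence on $p$ is sharp. Multiplying our lower bound by Pardon's gives a uniform statement.

**Corollary.** *There is an absolute constant $c'>0$ with $\delta(T_{p,q})\ge c'\sqrt{q/\log q}$. In particular, only finitely many torus knots have distortion below any given bound.*

### Hull number

Cantarella, Kuperberg, Kusner and Sullivan [CKKS] defined the $n$-th hull of a link $L\subset\mathbb R^3$ as the set of points through which every plane cuts $L$ at least $2n$ times. A component of the intersection counts once if $L$ changes sides there, and twice otherwise. The hull number $u$ of a link type is the largest $n$ such that every representative has nonempty $n$-th hull.

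For hull numbers we take representatives to be polygonal. By [CKKS, Lemma 2], lower bounds extend to all curves with an inscribed polygon of the same type, such as curves of finite total curvature.

The hull number is at most the bridge number, so $u(T_{p,q})\le p$. Izmestiev [I] proved $u(T_{p,q})\ge p/2$, and $u(T_{p,q})\ge3p/5$ when $p\mid q$. He showed that $u(T_{3,4})=2$, and conjectured that $u(T_{p,q})=p$ once $q$ is large in terms of $p$.

**Theorem B.** *If $q\ge16p(p+4)$, the torus link $T_{p,q}$ has hull number $p$. The quadratic order is necessary: $u(T_{p,kp})<p$ for $1\le k\le(p-1)/2$.*

### Method

Izmestiev and Pardon locate the genus of the torus carrying the knot, using spheres that meet the knot in few points. Their arguments stop working when the number of points reaches order $p$. We instead locate a loop that winds around just one of the two solid tori. This remains possible until the number of points reaches order $q/p$.

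If a 2-complex meets every such loop, it carries a mod 2 meridian surface of that solid torus. An index count in the style of normal surface theory bounds the Euler characteristic of this surface. But a surface of this kind that meets the knot rarely must have many crosscaps.

The last fact goes back to Bredon–Wood [BW] and Rubinstein [R]. Jaco–Rubinstein–Tillmann [JRT] used it to bound the size of triangulations. The use of Helly's theorem comes from [CKKS, I]. Working at a smallest scale and choosing cuts by averaging come from [P], and the spirals in Section 5 come from [S].

## 2. Finding an axis that avoids a 2-complex

### Splittings and axes

Fix a PL genus one Heegaard splitting $S^3=V_0\cup W_0$ with torus $\Sigma_0$. Let $\mu,\lambda$ be the basis of $H_1(\Sigma_0)$ in which $\mu$ bounds a disc in $V_0$ and $\lambda$ bounds a disc in $W_0$. Let $L_0\subset\Sigma_0$ be the standard torus link, a union of parallel essential curves of total class $q\lambda+p\mu$.

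Let $L\subset S^3=\mathbb R^3\cup\{\infty\}$ have type $T_{p,q}$. A **splitting** of $L$ is the image $(V,W,\Sigma)$ of $(V_0,W_0,\Sigma_0)$ under a homeomorphism of $S^3$ taking $L_0$ to $L$. An **axis** of the splitting is a loop in $\operatorname{int}V$, not necessarily embedded, that is nonzero in $H_1(V;\mathbb Z)$.

If an axis $\gamma$ represents $k$ times a generator, its linking number with a cycle on $\Sigma$ is
$$\operatorname{lk}(\gamma,\,a\lambda+b\mu)=\pm kb. \tag{1}$$
In particular, every axis links $L$. In the rest of this section, links, splittings and surfaces are PL.

### Slopes of surfaces in a solid torus

The following is a weak form of the results of [BW, R]. We include a proof.

**Lemma 1.** *Let $F\subset V$ be a connected, properly embedded compact surface, possibly nonorientable, that is nonzero in $H_2(V,\Sigma;\mathbb Z/2)$. Then $\partial F$ has an essential component. Its class $a\lambda+b\mu$ has $b$ odd and satisfies*
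$$|a/b|\le2\,(1-\chi(F)).$$

*Proof.* Mod 2, the class of $\partial F$ is $\mu$. So there are essential components, all parallel, and $b$ is odd. Call $a/b$ the slope of $F$.

Take a meridian disc $E$ of $V$ transverse to $F$, and induct on the number of components of $F\cap E$. If there are none, then $a=0$, and the claim holds because $\chi(F)\le1$.

Otherwise, surger $F$ along the subdisc of $E$ cut off by an innermost circle or, if there are no circles, by an outermost arc. The result has the same mod 2 class and meets $E$ in fewer components. Let $F'$ be a component with nonzero class. Then $\chi(F')\ge\chi(F)$. Indeed, a circle surgery adds $2$ to $\chi$ and a discarded component has $\chi\le2$, while an arc surgery adds $1$ and a discarded component has $\chi\le1$.

If $F'$ has the same slope as $F$, we are done. This is the case for a circle surgery.

An arc surgery changes $\partial F$ by a band move along an arc $d\subset\Sigma$. Let $N$ be a regular neighbourhood in $\Sigma$ of $d$ and the components of $\partial F$ that $d$ touches. If $N$ is a pair of pants, the old and new boundary curves can be made disjoint, so the slope is unchanged.

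Otherwise $N$ is a one-holed torus, and $d$ joins the two sides of a curve $C$, which is the only essential component of $\partial F$. The move replaces $C$ by a single curve that can be made to meet $C$ in two points. The surgered surface is therefore connected, so $\chi(F')=\chi(F)+1$. Its slope $a'/b'$ satisfies $|a/b-a'/b'|\le2/|bb'|\le2$. This completes the induction. ∎

### Reducing discs

A **complex** will mean a finite regular 2-dimensional cell complex $X$, PL embedded in $S^3$, that is the union of its faces. Each face $f$ is an embedded closed disc with $e(f)\ge2$ edges. We assume that $L$ misses the edges and is transverse to the faces. Put
$$n=|L\cap X|,\qquad m=\sum_f e(f).$$

A splitting is **generic** if $\Sigma$ misses the vertices and is transverse to the edges and faces. Its **complexity** is the lexicographically ordered pair
$$\big(\text{number of points of $\Sigma$ on edges},\ \ \text{number of circles of $\Sigma$ in open faces}\big).$$

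A generic torus $\Sigma$ cuts each face $f$ into compact planar surfaces, called **pieces**. Each piece lies in $V$ or in $W$. A **side** of a piece $P\subset f$ is a component of the intersection of $P$ with an edge of $f$. If $P$ has $s(P)$ sides, its **index** is
$$i(P)=\chi(P)-s(P)/2 .$$
If $\Sigma\cap f$ has $k$ arcs, the pieces of $f$ have total Euler characteristic $1+k$ and have $e(f)+2k$ sides. Hence
$$\sum_{P\subset f}i(P)=1-e(f)/2. \tag{2}$$

A piece of positive index is a disc with at most one side. Call it a **reducing disc** if it misses $L$. Call a face **reduced** if it contains no reducing disc.

**Lemma 2.** *Let $\beta$ be a reducing disc. Take finitely many loops that miss $\beta$, each of which is an axis or an essential loop on $\Sigma$. Then an ambient isotopy fixing $L$ and these loops takes the splitting to a generic splitting of smaller complexity.*

*Proof.* If $\beta$ has one side, then $\partial\beta$ is the union of an arc of $\Sigma$ and a segment inside an edge. Push $\Sigma$ across $\beta$ and past that segment. This removes two points of $\Sigma$ from the edges, and is supported in an arbitrarily small neighbourhood of $\beta$.

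If $\beta$ has no sides, it is a properly embedded disc in $V$ or $W$. Curves of class $\pm\mu$ or $\pm\lambda$ meet $L$, so $\partial\beta$ bounds a disc $\beta'\subset\Sigma$. This disc misses $L$, since the components of $L$ are essential. The sphere $\beta\cup\beta'$ bounds a ball in the solid torus containing $\beta$, and this ball meets $\Sigma$ in $\beta'$.

The given loops miss this ball, because they miss $\beta$ and cannot be contained in the ball. Push $\beta'$ across the ball and slightly past $\beta$. This removes the circle $\partial\beta$ from $\Sigma\cap X$ and adds nothing. ∎

### The main topological result

**Theorem 3.** *Suppose that*
$$q>n+p\,(2n+m).$$
*Then every generic splitting has an axis that misses all reduced faces and all reducing discs.*

A splitting of least complexity has no reducing discs, so it has an axis missing all of $X$. The more precise statement above is needed in Section 4.

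*Proof.* **Step 1: the index count.** In a reduced face $f$, every piece $P$ of positive index satisfies $i(P)\le|P\cap L|/2$. This is clear if $P$ has one side. If it has none, then $\partial P$ is inessential on $\Sigma$ or has class $\pm\mu$ or $\pm\lambda$, so it cannot meet $L$ exactly once.

Each point of $L\cap f$ lies in two pieces. So the positive indices in $f$ sum to at most $|L\cap f|$. By (2), the absolute values of the negative indices in $f$ sum to at most $|L\cap f|+e(f)/2-1$. This expression is nonnegative for every face, reduced or not. Therefore
$$\sum_{f\text{ reduced}}\ \sum_{P\subset f,\ i(P)<0}|i(P)|\ \le\ n+m/2-1. \tag{3}$$

**Step 2: a mod 2 cycle.** Let $Y$ be the union of the reduced faces and the reducing discs, and suppose that every axis meets $Y$. Use $\mathbb Z/2$ coefficients. Then the restriction $H^1(\operatorname{int}V)\to H^1(\operatorname{int}V\setminus Y)$ is zero. By Lefschetz duality, so is
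$$H_2(V,\Sigma)\to H_2\big(V,\Sigma\cup(Y\cap V)\big).$$
By the exact sequence of the triple, the nonzero class of $H_2(V,\Sigma)$ is represented by a relative cycle in $Y\cap V$. Such a cycle is a collection of pieces in $Y\cap V$ in which each side occurs an even number of times.

**Step 3: an embedded surface.** Remove small balls about the vertices of $X$. This changes neither $\chi(P)$ nor $s(P)$ for any piece. Along each side, pair off consecutive pieces of the cycle in their cyclic order, and pull the pairs slightly apart. The result is an embedded surface. It meets the boundaries of the small balls in disjoint circles, which we cap off by disjoint discs in the balls.

We obtain a properly embedded surface in $V$ with the same mod 2 class. Let $F$ be a component with nonzero class. Since sides are glued in pairs, $\chi(F)$ is the sum of the indices of its pieces plus the number of its caps. Reducing discs have positive index, so (3) gives
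$$1-\chi(F)\le n+m/2 .$$
All changes were made away from $L$, so $|\partial F\cap L|\le n$.

By Lemma 1, $\partial F$ has a component of class $a\lambda+b\mu$ with $b\neq0$ and $|a|\le(2n+m)|b|$. Its algebraic intersection number with $L$ gives
$$n\ \ge\ |qb-pa|\ \ge\ |b|\,\big(q-p(2n+m)\big)\ >\ n,$$
a contradiction. ∎

## 3. Hull numbers: proof of Theorem B

Let $L\subset\mathbb R^3$ be a polygonal link of type $T_{p,q}$, and fix a PL splitting with $\Sigma\subset\mathbb R^3$. Call a plane **thin** if it is in general position with respect to $L$ and $\Sigma$ and meets $L$ in fewer than $2p$ points.

As observed in [I], a thin plane $S$ meets $\Sigma$ only in inessential curves. Indeed, $S$ and $\Sigma$ induce the same framing on each intersection curve, namely the zero framing. So an essential curve would have class $\pm\lambda$ or $\pm\mu$, and would meet $L$ at least $p$ times. There would be at least two such curves, since $S\cap\Sigma$ is zero in $H_1(\Sigma;\mathbb Z/2)$.

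It follows that exactly one component of $\Sigma\setminus S$ has genus one, and its complement in $\Sigma$ is a union of disjoint discs. Call the open half-space containing it **large**, and the other one **small**. The small half-space contains no essential loop of $\Sigma$. By (1) it contains no axis either, because the large half-space contains a loop of class $\mu$.

**Lemma 4.** *If $q\ge16p(p+4)$, four small half-spaces cannot cover $L$.*

*Proof.* Suppose they do. After a small perturbation, their boundary planes are in general position. Together with the vertex $\infty$, the planes form a complex $X\subset S^3$ for which the splitting is generic. Each plane is cut by three lines into four faces with three edges and three faces with two edges. So $m=72$ and $n\le8p-8$, and
$$n+p(2n+m)\le16p^2+64p-8<q .$$

We can remove reducing discs without changing which sides are small. Let $\beta$ be a reducing disc and $S$ one of the four planes. The set $\beta\cap\Sigma$ is an arc or an inessential circle, and it either lies in $S$ or meets $S$ at most in its endpoints. So the genus one component of $\Sigma\setminus S$ contains an essential loop missing $\beta$. Choose such a loop for each plane and apply Lemma 2. These loops remain essential loops on the new torus, so the large sides are unchanged.

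After finitely many steps, all faces are reduced. Theorem 3 then gives an axis in an open convex cell of the arrangement. This cell meets $L$, because the axis links $L$. Hence the cell lies in one of the four small half-spaces, which is impossible. ∎

**The hull number for large $q$.** Assume $q\ge16p(p+4)$. Intersect the closures of all large half-spaces with the convex hull of $L$. By Lemma 4, any four of these compact convex sets meet. By Helly's theorem they have a common point $x$. We show that $x$ lies in the $p$-th hull.

Suppose a plane through $x$, say $\{z=0\}$, cuts $L$ fewer than $2p$ times. For small $\varepsilon>0$ the planes $\{z=\pm\varepsilon\}$ are thin. By the choice of $x$, both $\{z<-\varepsilon\}$ and $\{z>\varepsilon\}$ are small.

Perturb $L$ inside the slab $|z|<\varepsilon$ by an ambient isotopy. Make $L$ monotone at each crossing of $\{z=0\}$. Give it one extremum at each glancing intersection, and two extrema on each link component that lay in the plane. Now every level plane in the slab meets $L$ in fewer than $2p$ points. We may also arrange that, in the slab, $z|_\Sigma$ is a Morse function with distinct critical values.

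Consider the rank of the image of
$$H_1(\Sigma\cap\{z<t\})\to H_1(\Sigma).$$
It is $0$ or $2$ at each generic level $t\in[-\varepsilon,\varepsilon]$, since that level is thin. It changes by at most one at a critical level, so it is constant. But it is $0$ at $t=-\varepsilon$ and $2$ at $t=\varepsilon$. This contradiction proves $u(T_{p,q})=p$.

**The quadratic order is necessary.** We adapt the constructions in [I, §5]. Let $1\le k\le(p-1)/2$. Push one component of $T_{p,kp}$ close to the core of $V$, which it follows $k$ times. Push the other $p-1$ components into $W$, where they form a closed braid with $k$ full twists.

Take a horizontal triangle $A_1A_2A_3$. Place the core of $V$ as the boundary of a narrow vertical strip along $A_2A_3$. Gather the twists of the other $p-1$ components near $A_1$. Their untwisted parts are parallel hairpins that leave $A_1$, pass through the strip, and return beneath it. Fan these out so that $\lceil(p-1)/2\rceil$ run along $A_1A_2$ and the rest run along $A_1A_3$.

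Let $\ell_1,\ell_2,\ell_3$ be the barycentric coordinates, extended to be constant on vertical lines. Making the braids monotone, we arrange that each arc of the link in $\{\ell_j>1/4\}$ has a single extremum of $\ell_j$. There are $p-1$ such arcs for $j=1$, and at most $\lceil(p-1)/2\rceil+k\le p-1$ for $j=2,3$.

Every point of space has $\ell_j\ge1/3$ for some $j$. The level plane of $\ell_j$ through that point cuts the link at most $2p-2$ times. So the $p$-th hull is empty, and Theorem B is proved. ∎

## 4. The lower bound for distortion

In this section $p$ and $q$ are coprime. We write $K$ and $K_0$ for $L$ and $L_0$.

### Three lemmas

**Lemma 5.** *Let $K\subset\mathbb R^3$ have type $T_{p,q}$. The infimum of the diameters of the axes in $\mathbb R^3$, over all splittings of $K$, is positive.*

*Proof.* An axis links $K$, so its convex hull meets $K$. By compactness and tameness, a small enough axis lies in a topological ball that meets $K$ in one unknotted arc. It is then conjugate in the knot group to a nonzero power of a meridian.

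The knot group is $\langle x,y\mid x^p=y^q\rangle$, where $y$ is the core of $V$. In its quotient $\mathbb Z/p*\mathbb Z/q$, an axis has finite order. The meridian normally generates this free product, so it is not conjugate into a factor. Hence it has infinite order, a contradiction. ∎

The next lemma lets us use more than a bound on length in balls. It uses the fact that nearby points of the knot are joined by a short arc.

**Lemma 6.** *Take a PL knot $K$ of type $T_{p,q}$ and a PL splitting. Let $B$ be a PL ball whose interior contains an axis. Let $\alpha$ be a closed subarc of $K$, or all of $K$, containing $K\cap B$. Then no axis of this splitting is null-homotopic in $S^3\setminus(B\cup\alpha)$.*

*Proof.* Suppose some axis is. Put $Z=(\Sigma\cap B)\cup\alpha$, so that $Z\cap K=\alpha$. Every loop in $Z$ has linking number zero with that axis. By (1), its class lies in $\mathbb Z\lambda$. So the inclusion $Z\to\Sigma$ lifts to the open annulus $\widetilde\Sigma$ that covers $\Sigma$ with fundamental group $\mathbb Z\lambda$.

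The preimage of $K$ in $\widetilde\Sigma$ consists of $p\ge2$ disjoint lines running from one end to the other. Since $\alpha$ is connected, the lift of $Z$ meets only one of them. The complement of any other of these lines is simply connected. Hence $H_1(Z)\to H_1(\Sigma)$ is zero.

On the other hand, the axis inside $B$ bounds a 2-chain in $B$, which we may take transverse to $\Sigma$. Its intersection with $\Sigma$ is a 1-cycle in $Z$ that is homologous in $V$ to that axis. So this cycle is nonzero in $H_1(\Sigma)$, a contradiction. ∎

The third lemma is needed only because the knot may not be polygonal. It is a variant of the straightening argument in [P, §2.3]. We use Moise's theorem that every homeomorphism of $S^3$ is a uniform limit of PL homeomorphisms [M].

**Lemma 7.** *Let $K=h(K_0)\subset\mathbb R^3$, where $h$ is a homeomorphism of $S^3$. Let $X\subset\mathbb R^3$ be a complex with flat faces. Suppose $K$ meets $X$ in $n$ points, none on an edge, with no transversality assumed. Then there are PL homeomorphisms $g$ arbitrarily close to $h$ such that $g(K_0)$ misses the edges and meets the faces transversally in at most $n$ points.*

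*Proof.* Choose disjoint tiny convex PL balls $U_j$ about the intersection points $x_j$, each meeting $X$ in a flat disc $E_j$. Choose PL ball neighbourhoods $N_j$ of the points $h^{-1}(x_j)$, each meeting $K_0$ in one arc, with $h(N_j)\subset\operatorname{int}U_j$. If a generic PL homeomorphism $g$ is close enough to $h$, then:

- $g(N_j)\subset\operatorname{int}U_j$;
- $g(K_0)$ meets $X$ only in the interiors of the balls $g(N_j)$;
- the straight homotopy from $h|_{K_0}$ to $g|_{K_0}$ misses $X\cap g(\partial N_j)$.

The last property holds because the compact set $X\cap h(\partial N_j)$ misses $K$.

Let $E_j^0$ be the closure of the component of $E_j\setminus g(N_j)$ containing $\partial E_j$. Its other boundary circles bound disjoint discs in $E_j$, and at most one of these discs contains $x_j$. So at most one of the circles links $K$, and hence at most one links $g(K_0)$. Thus at most one separates the two points of $g(K_0)$ on the sphere $g(\partial N_j)$.

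We can therefore cap these circles by disjoint discs in $g(N_j)$ that meet $g(K_0)$ transversally and at most once in total. This turns $E_j^0$ into a properly embedded disc $E_j'\subset U_j$ with $\partial E_j'=\partial E_j$. By the PL Schoenflies theorem, a PL homeomorphism of $U_j$ fixing $\partial U_j$ takes $E_j'$ to $E_j$. Compose $g$ with these homeomorphisms. ∎

### Proof of the lower bound

Let $K$ be a rectifiable curve of type $T_{p,q}$ with finite distortion $D\ge1$. All implied constants in this proof are absolute. We show that
$$q/p=O(D\log 2D). \tag{4}$$
This gives the lower bound in Theorem A, since either $D\ge q/p$ or $\log 2D\le\log(2q/p)$.

**Step 1: a nearly smallest axis.** Rescale so that the infimum in Lemma 5 equals $2$. Choose a splitting with an axis $\gamma$ of diameter less than $3$. Put the origin $o$ at a point of $K$ in the convex hull of $\gamma$. Then $\gamma\subset(-3,3)^3$.

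Let $\alpha$ be the set of points of $K$ within arclength $7D$ of $o$. It has length at most $14D$, and it contains every point of $K$ within Euclidean distance $7$ of $o$.

**Step 2: a dyadic complex.** Choose the integer $J$ with $7D<2^J\le14D$. For $\xi\in[0,2^J]^3$, consider the nested cubical grids with vertex sets $\xi+2^j\mathbb Z^3$, for $0\le j\le J$.

Start with the $3\times3\times3$ block of cubes of side $2^J$ whose central cube contains $o$. Whenever a closed cube of side greater than $1$ meets $\alpha\cup[-3,3]^3$, divide it into eight. Let $X$ be the union of the boundaries of all cubes that arise.

This is a complex. Its vertices are the corners of the cubes. Its edges are the segments into which these vertices cut the edges of the cubes. Its faces are the inclusion-minimal squares among the faces of the cubes.

Every cube of side $2^j$ that arises lies within distance
$$2\sqrt3\cdot2^j+3\sqrt3<9\cdot2^j$$
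of $\alpha$. Since $\alpha$ can be covered by $O(1+D/2^j)$ balls of radius $2^j$, there are $O(1+D/2^j)$ such cubes. So there are $O(D)$ cubes in all. Each vertex lies on at most six edges, and each edge on at most four faces. Hence
$$m=O(D).$$

By the definition of distortion, the points of $K$ in cubes of side $2^j$ all belong to
$$K_j=\{x\in K: d_K(o,x)\le16D\,2^j\}.$$
The set $K_j$ does not depend on $\xi$ and has length at most $32D\,2^j$.

Now choose $\xi$ uniformly at random. By the one-dimensional area formula, the expected number of points in which $K_j$ meets the planes of the grid of mesh $2^j$ is at most $3\operatorname{length}(K_j)/2^j\le96D$. Almost surely $K$ misses all grid lines, because its coordinate projections have area zero. We can therefore fix $\xi$ so that $K$ misses the edges of $X$ and
$$|K\cap X|\le96D(J+1)=O(D\log2D).$$

Let $B$ be the union of the closed unit cubes meeting $[-3,3]^3$. It is a box contained in $[-4,4]^3$, and hence in the open ball of radius $7$ about $o$. We have $\partial B\subset X$ and $\gamma\subset\operatorname{int}B$.

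The components of $S^3\setminus X$ are open balls, which we call **cells**. They are the open undivided cubes and the exterior of the initial block. A cell that is not a unit cube misses $B$, and its closure misses $\alpha$.

**Step 3: passing to a PL knot.** Let $h$ be the homeomorphism defining the splitting of Step 1. Apply Lemma 7 with $\varphi=gh^{-1}$ very close to the identity. Put $K'=\varphi(K)$ and $\alpha'=\varphi(\alpha)$. Then $n=|K'\cap X|=O(D\log2D)$, and the following hold.

1. Some generic PL splitting of $K'$ has an axis in $\operatorname{int}B$.
2. We have $K'\cap B\subset\alpha'$, and every cell that is not a unit cube misses $B\cup\alpha'$.
3. No axis of any splitting of $K'$ lies in a unit cube of the decomposition.

For the third statement, $\varphi^{-1}$ would take such an axis to an axis for $K$. Its diameter would be less than $2$, since $\sqrt3<2$, contrary to Step 1.

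**Step 4: the contradiction.** Suppose that $q>n+p(2n+m)$. Among the generic PL splittings of $K'$ that have an axis in $\operatorname{int}B$, choose one of least complexity. By Lemma 2,

$(*)$ *every reducing disc meets every axis that lies in $\operatorname{int}B$.*

In particular, every face disjoint from $\operatorname{int}B$ is reduced. All other faces are contained in $B$.

Theorem 3 gives an axis $\gamma'$ that misses all reduced faces and all reducing discs. It misses $\partial B$, so it lies either outside or inside $B$. If it lies outside, it misses $X$. If it lies inside, then by $(*)$ there are no reducing discs. All faces are then reduced, and again $\gamma'$ misses $X$.

So $\gamma'$ lies in a cell. By statement 3, this cell is not a unit cube. By statement 2, it is an open ball disjoint from $B\cup\alpha'$. This contradicts Lemma 6.

Therefore $q\le n+p(2n+m)=O(pD\log2D)$, which is (4). ∎

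## 5. The upper bound for distortion

We extend Studer's upper bound to all $p$. In this section implied constants depend on $p$.

Write $q=pk+q_0$ with $1\le q_0<p$. We may assume $k\ge3$, since this excludes only finitely many knots. The knot $T_{p,q}$ is the closure of the $p$-strand braid $\Delta^{2k}b_0$, where $\Delta^2$ is the full twist and $b_0$ depends only on $p$ and $q_0$. Since $\Delta^2$ is central, we may conjugate $b_0$ so that its permutation is $j\mapsto j+1 \pmod p$.

Put $R=k^{1/(2p)}$. Define radii $s_j<t_j$, for $1\le j\le p$, by
$$t_p=1/4,\qquad s_j=t_j/R,\qquad t_{j-1}=s_j/2 .$$
Then $1/s_1=O(\sqrt k)$. In cylindrical coordinates $(\rho,\theta,z)$, let strand $j$ consist of the following three arcs, in order:

- the segment $\rho=s_j+j|z|$, with $\theta=0$ and $-1\le z\le0$;
- the spiral $\rho=s_jR^{\theta/(2\pi k)}$, with $0\le\theta\le2\pi k$ and $z=0$;
- the segment $\rho=t_j+jz$, with $\theta=0$ and $0\le z\le1$.

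The strands stay in radial order and each turns $k$ times about the $z$-axis. After a reflection if necessary, they form $\Delta^{2k}$. The length of each spiral per unit of radius is
$$M=\sqrt{1+(2\pi k/\log R)^2}=O(k/\log k).$$

Close the braid according to $b_0$ by polygonal arcs outside the cylinder $\{\rho\le p+1,\ |z|\le1\}$, leaving it vertically. The endpoints of strand $j$ are within $1/4$ of the fixed points $(j,0,\pm1)$. So the closing arcs can be chosen from a compact family of embedded arc systems independent of $k$. The resulting knot has length $O(M)$ and traverses the strands in the order $1,\dots,p$.

We bound $d_K(x,y)/|x-y|$ in three cases.

*One point lies on a closing arc.* Then either $|x-y|$ is bounded below by a positive constant, or $d_K(x,y)=O(|x-y|)$. The ratio is $O(M)$.

*Both points lie on one strand.* The height $z$ is monotone along the strand. So the straight parts between the points have length $O(|z(x)-z(y)|)$. The spiral part has length at most
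$$M\big(|\rho(x)-\rho(y)|+p\,|z(x)-z(y)|\big).$$
The ratio is again $O(M)$.

*The point $x$ lies on strand $i$ and $y$ lies on strand $j>i$.* The function $\rho-t_i-i|z|$ is $p$-Lipschitz and is nonpositive at $x$. At $y$ it is at least $\rho(y)/p$, because
$$t_i+i|z(y)|\le\tfrac{p-1}{p}\big(s_j+j|z(y)|\big)\le\tfrac{p-1}{p}\,\rho(y).$$
Hence $|x-y|\ge\rho(y)/p^2$. The forward arc from $x$ to $y$ follows spirals only at radii at most $\rho(y)$, and different spirals have disjoint ranges of radii. So its length is at most $O(1)+M\rho(y)$. Since $\rho(y)\ge s_1$, the ratio is $O(\sqrt k+M)$.

Thus $\delta(T_{p,q})=O(k/\log k)=O(q/\log q)$. This completes the proof of Theorem A. ∎
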